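\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\M}{\mathfrak M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Proof}{\noindent{\bf Proof:} }
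\newcommand{\EndProof}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\Large\bf Integral generators for the cohomology of moduli spaces of sheaves over arbitrary surfaces: the sharp range}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Markman proved that a smooth compact moduli space of stable sheaves on a Poisson surface has torsion free cohomology, generated over $\ZZ$ by the Chern classes of the K\"unneth factors of a universal class. We prove these conclusions in degrees $\leq 2c_2-O(1)$ for every projective surface with torsion free cohomology, every polarization and every rank $\geq 2$. On the moduli stack, strictly semistable sheaves are allowed, and the generators are free in this range. The coefficient $2$ is optimal. Relations appear in degree $2c_2+O(1)$ in every rank, and on a suitable rational surface the classes fail to generate in some degree $\leq 2c_2+3$.
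\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Let $S$ be a smooth connected complex projective surface and $H$ an ample line bundle. Let $v\in K^0_{top}(S)$ be a class of rank $r\geq 2$ with algebraic first Chern class, and set
\[
\delta(v):=c_2(v)-\frac{r-1}{2r}c_1(v)^2 .
\]
We write $\M(v)$ for the stack of Gieseker $H$-semistable sheaves of class $v$, and $M(v)$ for its projective moduli space. Both are singular in general. The cohomology of a quotient stack means equivariant cohomology. The universal sheaf $\E$ on $S\times\M(v)$ is classified by a map
\[
\tau\ :\ \M(v)\ \longrightarrow\ \B_v ,
\]
where $\B_v$ is the component of $v$ in the space $\Map(S,\ZZ\times BU)$ of continuous maps. We use the letter $\tau$ for any family of sheaves, and call the classes in the image of $\tau^*$ {\em tautological}.

Suppose that $H^*(S,\ZZ)$ is torsion free. A homogeneous basis $\{x_i\}$ of $K^*_{top}(S)$ then gives a K\"unneth decomposition $[\E]=\sum x_i\otimes e_i$. The factors $e_i$ have Chern classes $c_j(e_i)$ of degree $2j>0$, where $j$ is a half-integer if $e_i$ is odd \cite[Definition 19]{Mar}.

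Markman's theorem \cite[Theorem 1]{Mar} concerns the case where $S$ is symplectic or Poisson, $v$ is primitive, and all semistable sheaves of class $v$ are stable. It says that the corresponding Chern classes generate $H^*(M(v),\ZZ)$, that this ring is torsion free, and that its odd part vanishes if $H^1(S,\ZZ)=0$. Our main result drops these hypotheses in a range of degrees.

\begin{thm}\label{main}
There is a constant $C=C(S,H,r)$ such that, for every $v$ of rank $r$, the map $\tau$ induces isomorphisms on integral homology and cohomology in degrees
\[
i\ \leq\ 2\delta(v)-C .
\]
If $H^*(S,\ZZ)$ is torsion free, the following statements hold in these degrees.
\begin{enumerate}
\item $H^*(\M(v),\ZZ)$ is the tensor product of the polynomial ring on the even classes $c_j(e_i)$ and the exterior algebra on the odd ones.
\item $H^i(\M(v),\ZZ)$ is torsion free. It vanishes for odd $i$ if $H^1(S,\ZZ)=0$.
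\item Assume that $v$ is primitive and that semistable sheaves of class $v$ are stable. Then $H^*(M(v),\ZZ)$ is generated by the Chern classes of the K\"unneth factors of a universal class, and part 2 holds for $M(v)$.
\end{enumerate}
\end{thm}

One might hope that generation holds in all degrees once $c_2$ is large. This is false, and the range above is sharp up to the additive constant.

\begin{thm}\label{sharp}
\begin{enumerate}
\item Let $S=\PP^2$ and $r\geq2$. For $\delta(v)\gg0$, the map $\tau^*$ has a kernel in degree $2\delta(v)+O(1)$.
\item There are a rational surface, a class $c_1$, and polarizations $H_\pm$ with $c_1\cdot H_\pm$ odd, with the following property. For every $c_2\geq1$, one of the two fine moduli spaces $M_{H_\pm}(2,c_1,c_2)$ has a rational cohomology class of degree $\leq 2c_2+3$ which is not tautological.
\end{enumerate}
\end{thm}

We do not compute $C$. For $r\geq3$ we do not know whether generation, without freeness, persists beyond the range of Theorem \ref{main}. When $K_S\cdot H<0$, as on a non-symplectic Poisson surface, it persists in all degrees, with no condition on $v$ or genericity of $H$:

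\begin{prop}\label{negative}
If $K_S\cdot H<0$, then the whole ring $H^*(\M(v),\ZZ)$ is torsion free and generated by the $c_j(e_i)$.
\end{prop}

{\bf Related works:}
Markman's proof develops the diagonal method of Ellingsrud--Str{\o}mme \cite{ES} and Beauville \cite{Be}, and Proposition \ref{negative} is one more application of it. Totaro \cite{To} carried the method over to Hilbert schemes of points on any surface, using a formula of Gholampour and Thomas \cite{GT}. In higher rank, stabilization as $c_2\to\infty$ is an algebraic form of the conjecture of Atiyah and Jones \cite{AJ}. Taubes \cite{Ta} identified the direct limit of the instanton moduli spaces, and Li \cite{Li} computed the first two Betti numbers in rank two on any surface. Coskun and Woolf \cite{CW} conjectured that all Betti numbers of $M(v)$ stabilize. They proved this on rational surfaces with $K_S\cdot H<0$ in the absence of strictly semistable sheaves. Mandal \cite{Man} found an explicit range for $\PP^2$. The point of Theorem \ref{main} is that the range valid on the plane is valid on every surface, over $\ZZ$.

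On a general surface, $\Ext^2$ between distinct stable sheaves need not vanish, and the diagonal method breaks down. We use instead a vanishing theorem of Lefschetz type for sheaves which are locally free at a given point (Theorem \ref{vanishing}). As in \cite{Li}, we restrict sheaves to a curve and modify them along it. The sharp range comes from an induction on $c_2$: a modification lowering $c_2$ by $n$ costs $2n$ degrees, while the choice of the inverse modification gains $2rn$.

Section \ref{sec-tools} sets up compactly supported cohomology for stacks of sheaves and proves Proposition \ref{negative}. Section \ref{sec-vanishing} proves the vanishing theorem. Theorem \ref{main} is deduced in section \ref{sec-generators}, and Theorem \ref{sharp} is proved in section \ref{sec-sharp}.

\subsection{Notation}

Unless indicated otherwise, cohomology has coefficients in an arbitrary field $\Lambda$. We may assume that $H$ is very ample. Fix a smooth curve $D\in|H|$, of genus $g$, and a point $x\in D$. For sheaves of positive rank on $S$, degree and slope $\mu$ are taken with respect to $H$. For sheaves on $D$ they have their usual meaning, and $\chi_D$ is the Euler form of $D$.

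Twisting by $H$ preserves stability and $\delta$, so we always assume $0\leq\deg v<rH^2$. The symbols $C$ and $O(1)$ denote bounds depending only on $S,H,r$ and on any indicated subscripts. They may change from line to line, and never depend on $\Lambda$. Put $v_j:=v-j[\CC_x]$, so that $\delta(v_j)=\delta(v)+j$.

Let $\T^a(v)$ be the stack of torsion free sheaves of class $v$ with $\mu_{\max}\leq\mu(v)+a$. It is of finite type, and $\T(v):=\T^0(v)$ is the stack of $\mu$-semistable sheaves. Let $\U(v)\subset\T(v)$ be the open substack of sheaves which are locally free at $x$. By Bogomolov's inequality, $\T(v)$ is empty if $\delta(v)<0$.

\section{Compactly supported cohomology of stacks of sheaves}\label{sec-tools}

In section \ref{sec-kappa} we introduce groups $\hH^*$, which behave well under stratification. Section \ref{sec-estimates} contains numerical estimates. In section \ref{sec-pairs} we compare $\hH^*(\T(v))$ with $H^*(\M(v))$.

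\subsection{The lowest non-vanishing degree}\label{sec-kappa}

Let $X=[R/GL_N]$, where $R$ is a separated algebraic space of finite type. Let $St$ be the compact manifold of unitary $N$-frames in $\CC^m$, $m\gg0$, and set
\[
\hH^i(X):=H^{i+N^2}_c(R\times_{U(N)}St).
\]
Given a second presentation $[R'/GL_{N'}]$, the space built in this way from $R\times_XR'$ fibers over the one built from $R$, with fiber $\mathbb R^{N'^2}\times St'$. By the Thom isomorphism, $\hH^*(X)$ is independent of the presentation, and equals $H^*_c(X)$ if $X$ is an algebraic space. It is a module over $H^*(X)$. It has the usual properties of compactly supported cohomology: the long exact sequence of a closed substack and, for representable morphisms, proper pullback and the Leray spectral sequence.

Let $\kappa(X)$ be the least $i$ with $\hH^i(X)\neq0$, and put $\kappa(\emptyset)=\infty$. Projecting to the simply connected space $St/U(N)$ shows that $\kappa(X)=\kappa(R)-N^2$.

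\begin{lemma}\label{kappa}
\begin{enumerate}
\item If $Z\subset X$ is closed with complement $U$, then
\begin{gather*}
\kappa(X)\geq\min\{\kappa(U),\kappa(Z)\},\qquad \kappa(U)\geq\min\{\kappa(X),\kappa(Z)+1\},\\
\kappa(Z)\geq\min\{\kappa(X),\kappa(U)-1\}.
\end{gather*}
\item If $X\to Y$ is a bundle with fiber a variety $F$ and connected structure group, then $\kappa(X)=\kappa(Y)+\kappa(F)$.
\item Let $X\to Y$ be a morphism to an algebraic stack with connected affine automorphism groups. For $y\in Y(\CC)$, let $X_y$ be the fiber and $X_{[y]}=[X_y/\Aut(y)]$. Then
\[
\kappa(X)\ \geq\ \inf_y\kappa(X_{[y]})\ \geq\ \inf_y\{\kappa(X_y)-2\dim\Aut(y)\}.
\]
\item Let $d:A^0\to A^1$ be a map of vector bundles on $X$. Let $\K\subset A^0$ and $\K'\subset(A^1)^\vee$ be the loci of vectors killed by $d$ and by its transpose. Then $\kappa(\K)=\kappa(\K')+2(\rk A^0-\rk A^1)$.
\end{enumerate}
\end{lemma}

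\Proof
Part 1 is the long exact sequence. Part 2 is read off from the corner of the Leray spectral sequence, whose coefficient sheaves are constant. For part 3, stratify $Y$ into gerbes over separated schemes, and apply the Leray spectral sequence to the maps from the strata of $R$ to these schemes. This gives the first inequality, and part 2 gives the second.

Part 4 is an elementary case of dimensional reduction (compare \cite[Appendix]{Da}). Add to $d$ the identity of a trivial bundle of large rank. Then $\kappa(A^0\setminus\K)=\kappa(\K)+1$, and similarly for $\K'$. The hypersurface $\{(a,b):\langle b,da\rangle=1\}$ is an affine bundle of rank $\rk A^1-1$ over $A^0\setminus\K$, and of rank $\rk A^0-1$ over $(A^1)^\vee\setminus\K'$. Now apply part 2.
\EndProof

We will often stratify a stack by a canonical subobject, such as the maximal destabilizing subsheaf. In each case the subobject is the unique one maximizing a numerical invariant, and the subobjects with given invariants form a projective relative Quot scheme. The loci where the maximum is at least a given value are therefore closed. Each of the finitely many strata receives a proper bijection from the stack of objects equipped with their subobject. These two stacks have the same cohomology, and we identify them.

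\subsection{Numerical estimates}\label{sec-estimates}

\begin{lemma}\label{estimates}
Let $E_1,E_2$ be non-zero torsion free sheaves of rank $\leq r$, with all Harder--Narasimhan slopes in $[-a,a]$. Then $\hom(E_1,E_2)$ and $\ext^2(E_1,E_2)$ are at most $C_a$, and
\[
\delta(E_i)\geq-C_a,\qquad -\chi(E_1,E_2)\geq\delta(E_1\oplus E_2)-C_a .
\]
\end{lemma}

\Proof
The first assertion follows from the Le Potier--Simpson bound \cite[Theorem 3.3.1]{HL} for $\mathcal Hom(E_1,E_2)$ and $\mathcal Hom(E_2,E_1\otimes K_S)$. Let $r_i=\rk E_i$, $\delta_i=\delta(E_i)$ and $\xi=c_1(E_2)/r_2-c_1(E_1)/r_1$. Then
\begin{align*}
\delta(E_1\oplus E_2)&=\delta_1+\delta_2-\frac{r_1r_2}{2(r_1+r_2)}\xi^2,\\
-\chi(E_1,E_2)&=r_2\delta_1+r_1\delta_2+\frac{r_1r_2}{2}\bigl(-\xi^2+\xi\cdot K_S-2\chi(\OO_S)\bigr).
\end{align*}
As $\xi\cdot H$ is bounded, the Hodge index theorem bounds $-\xi^2$ and $-\frac12\xi^2+\xi\cdot K_S$ from below. The first formula and Bogomolov's inequality for the Harder--Narasimhan factors bound $\delta_i$ from below. Subtracting the two formulas gives the last inequality.
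\EndProof

Lemmas \ref{kappa}(3) and \ref{estimates} give the crude bound
\begin{equation}\label{crude}
\kappa(X)\geq -C\quad\text{for every $X$ representable over $\T(v)$.}
\end{equation}

We need three facts about the perverse $t$-structure with coefficients in $\Lambda$ (\cite[\S4]{BBD}, \cite[Chapter 5]{Di}).
\begin{enumerate}
\item[(P1)] If $X$ is locally defined by $m$ equations in a manifold of dimension $d+m$, where $m$ may vary, then $\Lambda_X[d]\in{}^pD^{\geq0}$. In particular, cohomology with supports in a closed subvariety $Z$ vanishes in degrees $<d-\dim Z$.
\item[(P2)] Proper direct image with fibers of dimension $\leq f$ sends ${}^pD^{\geq0}$ to ${}^pD^{\geq-f}$.
\item[(P3)] On an affine variety, objects of ${}^pD^{\geq0}$ have $H^i_c=0$ for $i<0$.
\end{enumerate}

\begin{lemma}\label{codim}
Fix $a\geq0$ and $q$. If $\delta(v)\gg0$, the restriction $H^i(\T^a(v))\to H^i(\M(v))$ is bijective for $i\leq q$.
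\end{lemma}

\Proof
A sheaf in the complement is an extension of $E''$ by $E'$, where both are torsion free with slopes bounded in terms of $a$. By Lemma \ref{estimates}, the complement has dimension at most
\[
-\chi(E',E')-\chi(E'',E'')-\chi(E'',E')+C_a\ \leq\ -\chi(v,v)-\delta(v)+C_a .
\]
Write $\T^a(v)=[R/GL_N]$, with $R$ open in a Quot scheme. By deformation theory, (P1) applies to $R$ with $d=N^2-\chi(v,v)$.
\EndProof

\subsection{Stable pairs and the class of the diagonal}\label{sec-pairs}

We will use the following observation twice. Let $\pi$ be a vector bundle of rank $n$, and $Z$ a closed subset of its total space of codimension $\geq c$ in every fiber. Then {\em removing $Z$ does not change cohomology in degrees $<2c-1$}. Indeed, by Verdier duality the direct image with supports in $Z$ is $R\mathcal Hom(R\pi_!\Lambda_Z,\Lambda)[-2n]$, which lies in degrees $\geq2c$.

\begin{prop}\label{theta}
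For $i\leq2\delta(v)-C$ there are isomorphisms $\hH^{i-1}(\T(v))\cong H^i(\M(v))$, compatible up to sign with multiplication by $H^*(\T(v))$.
\end{prop}

\Proof
Take $N\gg0$. Let $\W$ be the vector bundle on $\T(v)$ with fibers $H^0(E(N))$, and $\W^\circ$ the complement of its zero section. Let $\cP\subset\W^\circ$ be the open substack of pairs $(E,s)$ such that $E$ is Gieseker semistable and $s$ lies in no proper subsheaf with the same reduced Hilbert polynomial. Then $\cP$ is a projective scheme (\cite[Theorem 4.12]{LP}, \cite[\S12.1]{JS}). Consider the maps
\[
\hH^{i-1}(\T(v))\longrightarrow\hH^i(\W^\circ)\longleftarrow H^i(\cP)\longleftarrow H^i(\M(v)).
\]
The first is a boundary map, and is bijective because $\rk\W$ is large. The last is bijective by the observation above: the subsheaves in question vary in Quot schemes independent of $N$, and their spaces of sections have codimension $\geq\rk\W/r$.

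It remains to show that $\kappa(\W^\circ\setminus\cP)\geq2\delta(v)-C$. Stratify $\T(v)\setminus\M(v)$ by the maximal Gieseker destabilizing subsheaf $E'$, and send $E$ to $(E',E'')$, where $E''=E/E'$. Both sheaves are $\mu$-semistable of slope $\mu(v)$. The fibers are $[\Ext^1(E'',E')/\Hom(E'',E')]$, so Lemmas \ref{kappa} and \ref{estimates} give the bound over $\T(v)\setminus\M(v)$. Over $\M(v)$, use instead the smallest subsheaf $E'$ which contains $s$ and has the same reduced Hilbert polynomial. The fibers over $((E',s),E'')$ have the same form.
\EndProof

The next lemma is the diagonal argument of \cite{ES,Mar}.

\begin{lemma}\label{diagonal}
Let $X$ be a smooth projective variety carrying a family of sheaves of class $w$. If the class $\Delta$ of the diagonal lies in $(\tau\times id)^*H^*(\B_w\times X,\ZZ)$, then $\tau^*$ is split surjective, with any coefficients.
\end{lemma}

\Proof
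Write $\Delta=(\tau\times id)^*\widetilde\Delta$. A splitting is $y\mapsto\int_X\widetilde\Delta\cup y$.
\EndProof

Suppose that $H^*(S,\ZZ)$ is torsion free. By the K\"unneth theorem in $K$-theory, the factors $e_i$ identify $\B_v$, up to weak equivalence, with a product of copies of $BU$ and $U$. Hence
\begin{equation}\label{free}
H^*(\B_v,\ZZ)=\ZZ[c_j(e_i):e_i\text{ even}]\otimes\textstyle\bigwedge[c_j(e_i):e_i\text{ odd}].
\end{equation}

\noindent{\bf Proof of Proposition \ref{negative}:}
The surface is birationally ruled, so (\ref{free}) applies. We have $\Ext^2(E,F)=0$ for $E,F\in\M(v)$, so $\cP$ is smooth. Given $(E,s),(F,t)\in\cP$, evaluation at $s$ is injective on $\Hom(E,F)$. The cone of $R\Hom(E,F)\to H^0(F(N))$ is therefore a vector bundle on $\cP\times\cP$, of rank $\dim\cP$. The section defined by $t$ vanishes exactly when $t=fs$ for a homomorphism $f$, which is then unique and an isomorphism. Its zero scheme is thus the diagonal. By Lemma \ref{diagonal}, $\tau^*$ maps (\ref{free}) onto $H^*(\cP,\ZZ)$ and has a splitting. Now let $N\to\infty$.
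\EndProof

\section{Sheaves which are locally free at a point}\label{sec-vanishing}

Given a vector bundle $P$ on $D$, let $\V(v,P)$ be the stack of pairs $(E,\psi)$ with $E\in\U(v)$ and $\psi\in\Hom(E,P)$. Thus $\V(v,0)=\U(v)$.

\begin{thm}\label{vanishing}
There is a constant $C_*=C_*(S,H,r)$ such that $\kappa(\V(v,P))\geq2\delta(v)-C_*$ for all $v$ and $P$. In particular, $\kappa(\U(v))\geq2\delta(v)-C_*$.
\end{thm}

The bundle $P$ is needed only for the induction. Section \ref{sec-bounded} treats sheaves whose restriction to $D$ is not too unstable. Section \ref{sec-modifications} studies modifications along very negative quotients of the restriction. The two are combined in section \ref{sec-induction}.

\subsection{Sheaves with bounded restriction to the curve}\label{sec-bounded}

For a vector bundle $V$ of rank $r$ on $D$, let $\U_V(v)\subset\U(v)$ be the reduced locally closed substack where $E|_D/\text{torsion}\cong V$.

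\begin{lemma}\label{bounded}
Fix a line bundle $L$ on $D$. If $\Hom(V,L)=0$, then $\kappa(\U_V(v))\geq2\delta(v)-C_L$.
\end{lemma}

\Proof
Constants in this proof may depend on $L$. We may assume $\delta(v)\geq0$. Every quotient bundle $V''$ of $V$ has $\chi_D(V'',L)\leq0$. So the relevant bundles $V$ form a bounded family, and the length $t=\deg v-\deg V$ of the torsion of $E|_D$ is bounded. In Steps 1--3 we assume $t=0$.

{\bf Step 1: Framed sheaves.}
Choose a finite map $\pi:S\to\PP^2$ and a line $\ell$ with $\pi^*\ell=D$. Choose $s$, independent of $V$, such that the degrees of the summands of $\pi_*V$ differ by at most $s$, and those of $\pi_*\OO_D$ lie in $[-s,0]$. Put $n=3s+1$.

For a vector bundle $F$ on $nD$ extending $V$, let $X_F$ parametrize {\em all} torsion free sheaves $E$ of class $v$ with an isomorphism $E|_{nD}\cong F$. These sheaves have bounded slopes, since saturated subsheaves of $E$ restrict to subsheaves of $V$. Define $X'_\F$ in the same way on $\PP^2$, for a bundle $\F$ on a multiple of $\ell$. We claim that $X_F$ is a closed subscheme of the moduli space $M(N,c)$ of torsion free sheaves on $\PP^2$ trivialized along $\ell$, for a suitable rank $N$ and second Chern class $c$.

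In a flat projective family, a functor of homomorphisms is represented by $\mathrm{Spec}\,\Sym$ of a coherent sheaf. A fiberwise injective linear map between two such functors is a closed immersion, by Nakayama's lemma. This has two consequences.
\begin{enumerate}
\item[(a)] The forgetful map $X'_\F\to X'_{\F|_{j\ell}}$ is a closed immersion if $j$ exceeds all differences of degrees of summands of $\F|_\ell$. Indeed, $\Hom(\F|_\ell,\F|_\ell(-i))=0$ for $i\geq j$, so a framing has at most one extension. The same vanishing shows that these framed sheaves have no automorphisms.
\item[(b)] For $\F=\pi_*F$, the map $\pi_*:X_F\to X'_\F$ is a closed immersion. Indeed, for $G\in X'_\F$ we have $\Hom(\pi_*\OO_S\otimes G,G(-n))=0$, since $n>2s$. So the action of $\pi_*\OO_S$ on $\F$ has at most one lift to $G$. The module axioms are closed conditions.
\end{enumerate}
Now let $\F=\pi_*F$. If the summands of $\F|_\ell$ do not all have the same degree, write $\F|_\ell=F_1\oplus F_2$, where $F_1$ is the sum of those of highest degree. Replace $G$ by $G^-=\ker(G\to F_1)$. Then $G^-|_\ell\cong F_1(-1)\oplus F_2$, the sheaf $G^-$ inherits a framing along $(n-1)\ell$, and $G(-1)=\ker(G^-\to F_2)$. After at most $s$ such steps we get morphisms
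\[
X'_\F\longrightarrow X'_{\F^-}\longrightarrow X'_{\F|_{(s+1)\ell}},\qquad \F^-|_\ell\cong\OO_\ell(a)^N,
\]
whose composite is the forgetful map. By (a), the middle term is closed in $M(N,c)$, hence separated, and the composite is a closed immersion. So the first map is a closed immersion. With (b), this proves the claim.

{\bf Step 2: Artin vanishing.}
There is a projective morphism from $M(N,c)$ to an affine variety. Along each fiber, the framed double dual and the set of singular points are constant \cite[\S3]{NY}. The construction of Step 1 commutes with double duals and is injective on framed sheaves. Hence the same constancy holds along the fibers of the induced proper map on $X_F$.

Such a fiber consists of kernels of quotients of a fixed bundle $E^{\vee\vee}$, supported on a fixed finite set. Their length is $e\leq\delta(v)+C$, by Lemma \ref{estimates}. The punctual Quot scheme of length $e\geq1$ has dimension $re-1$ \cite{EL}, so the fibers have dimension $\leq r\delta(v)+C$.

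The tangent and obstruction spaces of $X_F$ are $\Ext^i(E,E(-nD))$, $i=1,2$ \cite{HL2}. Thus (P1) holds with $d=-\chi(E,E(-nD))=2r\delta(v)+O(1)$. By (P2) and (P3),
\[
\kappa(X_F)\geq r\delta(v)-C\geq2\delta(v)-C .
\]

{\bf Step 3: Removing the unstable sheaves.}
Stratify the $\mu$-unstable locus of $X_F$ by the maximal destabilizing subsheaf $E'$. Using Lemma \ref{kappa}(3), fix first $E'$ and $E''=E/E'$, and then the exact sequence
\[
0\to E'|_{nD}\to F\to E''|_{nD}\to0 .
\]
The automorphism groups involved have bounded dimension. The remaining fiber parametrizes lifts of this extension to $S$. It is empty or a torsor under $\Ext^1(E'',E'(-nD))$, which has dimension $\geq\delta(v)-C$ by Lemma \ref{estimates}. So the unstable locus has $\kappa\geq2\delta(v)-C$, and hence so does the semistable locus. These semistable loci are the fibers of the map $E\mapsto E|_{nD}$ on $\U_V(v)$, and $\dim\Aut(F)$ is bounded. This proves the case $t=0$, with a constant $C'$.

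{\bf Step 4: Torsion.}
We prove that $\kappa(\U_V(v))\geq2\delta(v)-2t-C'$, by induction on $\delta(v)$. Let $t>0$ and put $E_1=\ker(E\to V)(D)$. Then $E\subset E_1\in\U(v_{-t})$. The bundle $V_1=E_1|_D/\text{torsion}$ contains $V$ and agrees with it at $x$. In particular, $\Hom(V_1,L)=0$.

Conversely, $E$ is recovered from $E_1$, from such a subsheaf $V'\cong V$ of $V_1$, and from an arbitrary lift $V'\to E_1|_D$: it is the preimage in $E_1$ of the lift. The lifts form an affine space of dimension $rt_1$, where $t_1$ is the length of the torsion of $E_1|_D$.

Stratify by $t_1$. On each reduced stratum the torsion and the bundle $V_1$ vary in flat families. The locus where $V_1$ has a given isomorphism class is an affine bundle of rank $rt_1$ over a bundle on $\U_{V_1}(v_{-t})$ with connected structure group $\Aut(V_1)$. It therefore has
\[
\kappa\geq2rt_1+2(\delta(v)-t)-2t_1-C'\geq2\delta(v)-2t-C' .
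\]
Lemma \ref{kappa}(3) completes the induction.
\EndProof

\subsection{Elementary modifications}\label{sec-modifications}

Let $Q\neq0$ and $P$ be vector bundles on $D$ of rank $\leq r$. Consider triples $(E,\varphi,\psi)$, where $E$ is torsion free of class $v$ and locally free at $x$, $\varphi:E\to Q$ is surjective, and $\psi\in\Hom(E,P)$. The kernel $G$ of $\varphi$ is again locally free at $x$.

A subspace $W$ of the generic fiber of $E$ determines saturated subsheaves $G_W\subset G$ and $E_W\subset E$. For $\alpha\in[0,1]$ define the parabolic slope
\[
\mu_\alpha(W):=\bigl((1-\alpha)\deg G_W+\alpha\deg E_W\bigr)/\dim W .
\]
Let $\cS^\alpha=\cS^\alpha(Q,P)$ be the stack of $\mu_\alpha$-semistable triples. Thus $\cS^1$ is defined by the $\mu$-semistability of $E$, and $\cS^0$ by that of $G$. For $0<\alpha<1$, the maximal destabilizing subspace is a canonical subobject in the sense of section \ref{sec-kappa}: order the subpairs $(G'\subset E')$ with $\rk G'=\rk E'$ by slope, then by rank, then by $\chi(G')+\chi(E')$.

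For a bundle $Q'$ on $D$ of rank $\leq r$, we have
\begin{equation}\label{drop}
\delta(v-[Q'])=\delta(v)+\deg Q'+O(1).
\end{equation}

\begin{lemma}\label{walls}
If $\mu_{\max}(Q)\leq0$ and $\mu_{\min}(P)\geq-b$, then
\[
\kappa(\cS^1)\geq\min\{\kappa(\cS^0),\,2\delta(v)-C_b\}.
\]
\end{lemma}

\Proof
The sign of $\mu_\alpha(W)-\mu_\alpha(W')$ can change only at fractions $\alpha\in[0,1]$ with denominator $\leq r^2H^2$. Let $\alpha$ be one of these finitely many values, and let $\beta$ lie in an adjacent open interval. Then $\cS^\beta$ is open in $\cS^\alpha$. By Lemma \ref{kappa}(1), it suffices to show that
\[
\kappa(\cS^\alpha\setminus\cS^\beta)\geq2\delta(v)-C_b .
\]

{\bf Step 1: The fibers.}
Stratify by the maximal $\beta$-destabilizing subspace $W$. It has the same $\alpha$-slope as $E$. Put $B=G_W$ and $T=E/B$, so that
\[
0\to Q'\to T\to E''\to0,\qquad Q'=E_W/G_W\subset Q,\quad E''=E/E_W .
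\]
Send a triple to the data $y=(B,\psi|_B,T,T\to Q)$. The sheaves $B$, $G/B$ and $E''$ have bounded slopes, so $\dim\Aut(y)\leq\hom(B,B)+\hom(E'',G/B)\leq C$.

Fix $y$, and let $B^\bullet$ be the complex $B\to P$ in degrees $0,1$. Extensions of $T$ by $B$, together with an extension of $\psi|_B$, are classified by the vector space
\[
Z:=\Ext^1(T,B^\bullet).
\]
Their automorphism group $\Hom(T,B^\bullet)\subset\Hom(E'',B)$ has bounded dimension. The slopes of subspaces containing $W$ depend only on $y$. An extension which is locally free at $x$ is torsion free, since its torsion embeds in $Q'$. Hence a non-empty fiber over $y$ is $[Z^\circ/\Hom(T,B^\bullet)]$, where $Z^\circ\subset Z$ is defined by two conditions: $E$ is locally free at $x$, and $W$ is $\beta$-semistable. We must bound $\kappa(Z^\circ)$.

The first condition says that the connecting map $\mathrm{Tor}_1(T,\CC_x)\to B\otimes\CC_x$ is injective. This map depends linearly on $\zeta\in Z$. Let $Z_0$ be the subspace where it vanishes, which has codimension $\leq r^2$.

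The second condition depends only on the image $\xi$ of $\zeta$ in
\[
\Ext^1(Q',B)=\Hom(Q'(-D),B|_D).
\]
Indeed, for $W'\subset W$ the subsheaf $G_{W'}\subset B$ is independent of $\zeta$, and $(E_{W'}/G_{W'})(-D)$ is the kernel of the induced map $Q'(-D)\to(B/G_{W'})|_D$. Let $Z(W')\subset Z_0$ be the subspace where this induced map is zero. Along a coset of $Z(W')$, the class of $E_{W_1}$ is constant for every $W_1$ with $W'\subset W_1\subset W$. Call the coset {\em admissible} if, along it, $E$ is locally free at $x$ and $\mu_\beta(W')\geq\mu_\beta(E)$.

{\bf Step 2: Admissible cosets are large.}
Let $B'^\bullet$ be the complex $G_{W'}\to P$. We have an exact sequence
\[
0\to\Ext^1(E'',B^\bullet)\to Z\to\Ext^1(Q',B^\bullet)\to\Ext^2(E'',B^\bullet).
\]
The group $\Ext^1(Q',B'^\bullet)$ injects into $\Ext^1(Q',B^\bullet)$, since $B/G_{W'}$ is torsion free. Its preimage in $Z_0$ is contained in $Z(W')$. Therefore
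\begin{equation}\label{size}
\dim Z(W')\geq\ext^1(E'',B^\bullet)-\ext^2(E'',B^\bullet)+\ext^1(Q',B'^\bullet)-r^2 .
\end{equation}
Since $\Ext^2(E'',P)=0$, we have $\Ext^3(E'',B^\bullet)=0$. So the first two terms of (\ref{size}) contribute at least
\[
-\chi(E'',B)+\chi(E'',P)\ \geq\ \delta(v)+\deg Q'-C_b,
\]
by Lemma \ref{estimates} and (\ref{drop}).

For the third term, use the exact sequences
\begin{gather*}
0\to\Hom(Q',P)\to\Ext^1(Q',B'^\bullet)\to\Ext^1(Q',G_{W'})\to\Ext^1(Q',P),\\
0\to\Ext^1_D(Q',P)\to\Ext^1(Q',P)\to\Hom(Q',P(D)).
\end{gather*}
As $h^1(Q'^\vee\otimes P(D))\leq C_b$ by the bounds on the slopes, they show that
\[
\ext^1(Q',B'^\bullet)\geq\chi_D(Q'(-D),G_{W'}|_D)-C_b .
\]
If $Z(W')$ has an admissible coset, then $\deg G_{W'}\geq-C$. Since $\deg Q'\leq0$, the right hand side is then at least $-\deg Q'-C_b$. The two occurrences of $\deg Q'$ cancel. Thus every admissible coset has dimension at least $w:=\delta(v)-C_b$.

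{\bf Step 3: The semistability condition.}
Let $A$ be an admissible coset of $Z(W')$, and let $A^{ss}\subset A$ be the open subset where $W'$ is $\beta$-semistable. We show that $\kappa(A^{ss})\geq2w$, by induction on $\dim W'$. Since $\kappa(A)\geq2w$, it suffices to prove the same bound for $A\setminus A^{ss}$, which is empty if $\dim W'=1$.

Stratify $A\setminus A^{ss}$ by the maximal destabilizing subspace $W''\subset W'$, and fix $G_{W''}\in\Quot(B)$. The subspace $W''$ is maximal destabilizing exactly when it is semistable and every $W_1$ with $W''\subsetneq W_1\subset W'$ has smaller slope. The latter condition, and the numerical invariants of $W''$, are constant on cosets of $Z(W'')$. So the non-empty fibers of the projection to $A/Z(W'')$ are of the form $A_1^{ss}$, for admissible cosets $A_1$ of $Z(W'')$. The induction hypothesis and Lemma \ref{kappa}(3) give the bound.

Finally, $Z_0=Z(W)$, and the non-empty fibers of $Z^\circ\to Z/Z_0$ are sets $A^{ss}$. Hence $\kappa(Z^\circ)\geq2w$.
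\EndProof

\begin{lemma}\label{gain}
If $\mu_{\min}(P)>\mu_{\max}(Q)+2g$, then
\[
\kappa(\cS^0)\geq\inf_{P'}\kappa\bigl(\V(v-[Q],P')\bigr)-2r\deg Q-C,
\]
where $P'$ ranges over all vector bundles on $D$.
\end{lemma}

\Proof
The pair $(E,\varphi)$ is equivalent to a sheaf $G\in\U(v-[Q])$ and a map $\xi:Q(-D)\to G|_D$ which is injective on the fiber at $x$. There is an exact sequence
\[
0\to Q(-D)\stackrel{\xi}{\to}G|_D\to E|_D\to Q\to0 .
\]
Since $\Ext^1_D(Q,P)=0$, a map $\psi':G|_D\to P$ comes from $E$ if and only if $\psi'\xi=0$. The choices of $\psi$ then form an affine space of dimension $\chi_D(Q,P)$.

For a bundle $A$ with $Q(-D)\subset A\subset Q(-D+x)$, let $\K_A$ be the stack of data
\[
G\in\U(v-[Q]),\qquad A\stackrel{\xi}{\to}G|_D\stackrel{\psi'}{\to}P,\qquad\psi'\xi=0 .
\]
The stacks $\K_A$ are the closed substacks of $\K_{Q(-D)}$ where $\ker\xi(x)$ contains a given subspace $U$. By descending induction on $\dim U$ and Lemma \ref{kappa}, the locus where $\ker\xi(x)=U$ has $\kappa\geq\inf_A\kappa(\K_A)$. Taking $U=0$, we get
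\[
\kappa(\cS^0)\geq\inf_A\kappa(\K_A)+2\chi_D(Q,P).
\]

Over $\V(v-[Q],P)$, let $G^\bullet$ be the complex $G|_D\to P$ in degrees $0,1$. As $\Ext^1_D(A,P)=0$, the complex $R\Hom_D(A,G^\bullet)$ is represented by a map of vector bundles in degrees $0,1$. Its kernel is $\K_A$. By Serre duality, the kernel $\K'_A$ of the transpose has fibers $\Hom_D(G^\bullet,A\otimes K_D)$.

Since $\Hom(P,A\otimes K_D)=0$, an element of this group is the same as a class $\lambda\in\Ext^1_D(P,A\otimes K_D)$ together with a lift of $\psi'$ to the corresponding extension $P_\lambda$. So $\K'_A$ maps to a vector space with fibers $\V(v-[Q],P_\lambda)$. Parts 3 and 4 of Lemma \ref{kappa} give
\[
\kappa(\K_A)\geq\inf_{P'}\kappa(\V(v-[Q],P'))+2\chi_D(A,G|_D)-2\chi_D(A,P).
\]
Finally, $\chi_D(A,G|_D)=-r\deg Q+O(1)$ and $\chi_D(Q,P)-\chi_D(A,P)=O(1)$.
\EndProof

\subsection{The induction}\label{sec-induction}

\noindent{\bf Proof of Theorem \ref{vanishing}:}
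We use induction on $\delta(v)\in\frac1{2r}\ZZ$. The stacks are empty for $\delta(v)<0$.

By Lemma \ref{gain}, equation (\ref{drop}) and the inequality $r\geq2$, there is an integer $n>0$, {\em independent of $C_*$}, with the following property. If $Q,P$ are as in Lemma \ref{gain} and $\deg Q\leq-n$, then $\delta(v-[Q])<\delta(v)$, and the induction hypothesis gives
\begin{equation}\label{surplus}
\kappa(\cS^0(Q,P))\geq2\delta(v)-C_*+2(r-1)n-C\geq2\delta(v)-C_*+1 .
\end{equation}
Put $\gamma=2g+1$ and $b=n+(r+1)\gamma$. Fix a line bundle $L$ on $D$ of degree $-b$. Let $C_*$ exceed by at least $1$ the constants $C_L$ and $C_b$ of Lemmas \ref{bounded} and \ref{walls}.

Assume first that $\rk P\leq r$. One of the $r+1$ open intervals $(-n-(j+1)\gamma,\,-n-j\gamma)$, $0\leq j\leq r$, contains no Harder--Narasimhan slope of $P$. The filtration splits there, so $P=P_-\oplus P_+$, with slopes below and above the interval respectively. Take $m\gg0$ and set
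\[
X:=\V(v,P\oplus L^{\oplus m}).
\]
Over a sheaf $E$ with $\Hom(E,L)\neq0$, the fiber of $X$ is a vector space of dimension $\geq m$. So this part of $X$ has $\kappa\geq2m-C$. Over each $\U_V(v)$ with $\Hom(V,L)=0$, the stack $X$ is a vector bundle. Stratify by the length of the torsion of $E|_D$, and apply Lemma \ref{kappa}(3) to $E\mapsto V$. Lemma \ref{bounded} then gives $\kappa(X)\geq2\delta(v)-C_*$.

Now $\V(v,P)$ is closed in $X$. Stratify its complement by the Hilbert polynomial of the image $Q$ of $E\to P_-\oplus L^{\oplus m}$, and map the strata to the Quot scheme of the target. The fibers are stacks $\cS^1(Q,P_+)$ with
\[
Q\neq0,\qquad\mu_{\max}(Q)\leq-n,\qquad\mu_{\min}(P_+)\geq\max\{-b,\ \mu_{\max}(Q)+\gamma\}.
\]
By Lemma \ref{walls} and (\ref{surplus}), the complement has $\kappa\geq2\delta(v)-C_*+1$. Lemma \ref{kappa}(1) gives the required bound for $\V(v,P)$.

For general $P$, stratify $\V(v,P)$ by the image $P'$ of $\psi$, which has rank $\leq r$. The fibers over the Quot scheme of $P$ are the open substacks $\V^{sur}(v,P')\subset\V(v,P')$ where $\psi$ is surjective. These satisfy the same bound as $\V(v,P')$. This follows from Lemma \ref{kappa}, by applying the same stratification to their complements and using induction on $(\rk P',\deg P')$. The induction terminates because $\U(v)$ is bounded.
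\EndProof

\section{Integral generators via Hecke correspondences}\label{sec-generators}

In section \ref{sec-hecke} we show that cohomology in the range of Theorem \ref{main} is unchanged when $c_2$ increases. We use the correspondences underlying Baranovsky's operators \cite{Ba}. Section \ref{sec-rank-one} relates large families of sheaves to sheaves of rank one. The proof is completed in section \ref{sec-proof}.

\subsection{Adding a point}\label{sec-hecke}

Let $Y$ be the stack of inclusions $E'\subset E$ with $E\in\T(v)$ and $E/E'\cong\CC_x$. The projections $p:Y\to\T(v)$ and $p':Y\to\T(v_1)$ are projective. Let $u\in H^2(Y)$ be the first Chern class of the line $E/E'$.

Represent the derived restriction $\E|_x$ by a map of vector bundles $A^{-1}\to A^0$. Then $Y$ is the zero locus of a section of $(A^{-1})^\vee(1)$ on the bundle of quotient lines of $A^0$. Multiply by the pulled back Thom class, and integrate along the fibers. This defines a morphism $Rp_*\Lambda\to\Lambda[2-2r]$, compatible with base change. We obtain maps $p_!$ on $H^*$ and on $\hH^*$, satisfying the projection formula. We have $p_!(u^{r-1})=1$, and $p_!(u^{r-1+j})$ is a homogeneous polynomial of weight $j$ in the Chern classes of $\E|_x$. Set
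\[
\sigma(\beta):=p_!\bigl(u^{r-1}\cup p'^*\beta\bigr).
\]
This operator preserves degrees. It is defined in the same way on the stacks $\T^a$, and on $H^*$ it commutes with restriction between them. It preserves tautological classes, because the two universal classes on $S\times Y$ differ by $[\CC_x]\otimes\OO(1)$.

\begin{prop}\label{stability}
The map $\sigma:\hH^i(\T(v_1))\to\hH^i(\T(v))$ is bijective for $i\leq2\delta(v)-C$.
\end{prop}

\Proof
Let $\Quot_e$ be the scheme of length $e$ quotients of $\OO_S^r$ supported at $x$, and $V_e$ its tautological bundle. It has the same cohomology as the quiver variety $M(r,e)$, and its Poincar\'e polynomials are given by
\[
\sum_eP_t(\Quot_e)z^e=\prod_{d\geq1}\prod_{k=1}^r\bigl(1-t^{2(rd-k)}z^d\bigr)^{-1}
\]
\cite[\S3]{NY}. Its integral cohomology is torsion free, and is generated by the Chern classes of $V_e$ \cite[Theorem 1.2]{MN}. Each integer $j\geq1$ equals $rd-k$ for exactly one pair $(d,k)$, and then $d\leq j$. So $b_{2i}(\Quot_e)$ is the number of partitions of $i$ when $i\leq e$. Hence $\Lambda[c_1,c_2,\dots]\to H^*(\Quot_e)$ is bijective in degrees $\leq2e$.

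The construction of $\sigma$ also gives maps $\sigma_e:H^*(\Quot_{e+1})\to H^*(\Quot_e)$. On $\Quot_e$, the derived restriction to $x$ of the universal quotient is a Koszul complex $V_e\to V_e^{\oplus2}\to V_e$. Hence $\E|_x$ has trivial Chern classes, and $p_!(u^{r-1+j})=0$ for $j>0$. Since $[V_{e+1}]=[V_e]+[\OO(1)]$ on the correspondence, $\sigma_e$ sends a polynomial in the $c_j(V_{e+1})$ to the same polynomial in the $c_j(V_e)$. It is therefore bijective in degrees $\leq2e$.

Stratify $\T(v)$ by the length $e$ of $(E^{\vee\vee}/E)_x$. This is the largest length of a quotient of $\mathcal Ext^1(E,\OO_S)$ supported at $x$, so the convention of section \ref{sec-kappa} applies. Taking the double dual near $x$ makes the $e$-th stratum a bundle over $\U(v_{-e})$, with fiber $\Quot_e$ and connected structure group.

The correspondence $Y$ matches this stratum with the $(e+1)$-st stratum of $\T(v_1)$, over the same base, and $\sigma$ is compatible with the long exact sequences of the stratifications. On this pair of strata it is induced by a morphism of complexes on $\U(v_{-e})$ with stalks $\sigma_e$. The cone has constant cohomology sheaves, in degrees $\geq2e$. By Theorem \ref{vanishing}, its groups $\hH^i$ vanish for
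\[
i<2(\delta(v)-e)-C_*+2e=2\delta(v)-C_* .
\]
The only unmatched stratum is $\U(v_1)$, whose groups vanish in the same range. The five lemma completes the proof.
\EndProof

\begin{lemma}\label{bottom}
If $\delta(v)\geq C$, then $p^*:\hH^{-1}(\T(v))\to\hH^{-1}(Y)$ is bijective.
\end{lemma}

\Proof
The map is injective because $p_!(u^{r-1})=1$, so we compare dimensions. Let $\K^+(v)$ and $\K^-(v)$ be the total spaces of $\Hom(E,\CC_x)$ and $\Ext^1(\CC_x,E)$ over $\T(v)$. Lemma \ref{kappa}(4), applied to $A^{-1}\to A^0$, gives $\kappa(\K^+(v))=\kappa(\K^-(v))+2r$.

The complements of the zero sections in $\K^+(v)$ and in $\K^-(v_1)$ are the same $\CC^*$-bundle $Y^\circ$ over $Y$. For $\delta(v)$ large, $\kappa(\T(v))\geq-1$ by Proposition \ref{theta}. Lemma \ref{kappa}(1) then gives
\[
\kappa(\K^+(v_1))\geq2r+\min\{-1,\kappa(\K^+(v))\}.
\]
Starting from (\ref{crude}), a bounded number of steps yields $\kappa(\K^+(v))\geq2r-1$. Consequently $\kappa(Y^\circ)\geq0$, and $\hH^{-1}(\T(v))\cong\hH^0(Y^\circ)\cong\hH^{-1}(Y)$.
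\EndProof

\subsection{Reduction to rank one}\label{sec-rank-one}

\begin{lemma}\label{sections}
Let $\E$ be a flat family of torsion free sheaves of rank $\rho\geq2$ over a quotient stack $X$ of finite type, and fix $q$. For $n\gg0$ there is a morphism $X'\to X$, bijective on $H^{\leq q}$, and an exact sequence
\[
0\to\OO_S(-n)^{\oplus(\rho-1)}\to\E\to\mathcal J\to0
\]
on $S\times X'$, where $\mathcal J$ is a flat family of torsion free sheaves of rank one.
\end{lemma}

\Proof
In the vector bundle with fibers $H^0(E(n))^{\oplus(\rho-1)}$, let $X'$ be the open set where the sections define an injection with torsion free cokernel. A cokernel of homological dimension $\leq1$ has no zero-dimensional torsion. So outside $X'$ the sections are dependent along some curve.

Given $c$ and $E$, choose $2c$ curves in $|H|$ which avoid the singular points of $E$, with no three concurrent. Every curve meets their union in at least $c$ points. For $n\gg0$, uniformly in $E$, the sections of $E(n)$ take independent values at any $c$ points. Dependence at one point has codimension $2$, while the point moves in dimension $1$. So the complement of $X'$ has codimension $\geq c$ in every fiber. Now apply the observation in section \ref{sec-pairs}.
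\EndProof

\begin{lemma}\label{rank-one}
Let $w$ be a class of rank one with $c_2(w)\geq0$.
\begin{enumerate}
\item The map $\tau^*:H^*(\B_w)\to H^*(\T(w))$ is surjective.
\item Given $q$ and $c_1(w)$, it is injective in degrees $\leq q$ for infinitely many values of $c_2(w)$.
\end{enumerate}
\end{lemma}

\Proof
1) We have $\T(w)=S^{[m]}\times\mathrm{Pic}^{c_1(w)}(S)\times B\CC^*$, with $m=c_2(w)$. The product of the last two factors is weakly equivalent to a component of $\Map(S,BU(1))$. The classes $\det\E$ and $\E\otimes(\det\E)^{-1}$ are defined on $S\times\B_w$. So it suffices to treat $S^{[m]}$ with its universal ideal sheaf. There the integral class of the diagonal is $c_{2m}(-R\Hom(I_1,I_2))$, on any surface (\cite{GT}, \cite[Corollary 2.2]{To}). Lemma \ref{diagonal} applies.

2) Let $\mathrm{Mor}$ be the space of algebraic maps from $S$ to $\coprod_\rho\mathrm{Gr}_\rho(\CC^\infty)$. Its group completion is the semi-topological $K$-theory space of $S$, with homology $H_*(\mathrm{Mor})[\pi_0^{-1}]$. For a surface, the natural map from this completion to $\Map(S,\ZZ\times BU)$ is bijective on $\pi_i$ for $i\geq1$ (\cite{FHW}; see \cite{Gr} for its use in computing the homology of moduli stacks).

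The space $H_{\leq q}(\B_w)$ is finite dimensional, and all components of $\Map(S,\ZZ\times BU)$ are equivalent by translation. Hence there is an algebraic family of vector bundles of rank $\rho\geq2$, over a variety, for which $\tau_*$ is surjective in degrees $\leq q$. Lemma \ref{sections} turns it into families of rank one with the same property. Their discriminants $\delta$ tend to infinity with $n$. Twisting by a line bundle adjusts $c_1$.
\EndProof

\begin{lemma}\label{extend}
Given $v$ and $q$, there is an $a$ such that every class in $H^{\leq q}(\T(v))$ which extends to $\T^a(v)$ is tautological.
\end{lemma}

\Proof
Apply Lemma \ref{sections} to $X=\T(v)$, and let $w$ be the class of $\mathcal J$. Scale the extension class to zero. For large $a$, this is a homotopy from $X'\to\T^a(v)$ to a map which factors through
\[
\T(w)\to\T^a(v),\qquad J\mapsto\OO_S(-n)^{\oplus(r-1)}\oplus J .
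\]
By Lemma \ref{rank-one}(1), every class on $\T^a(v)$ becomes tautological on $X'$. In degrees $\leq q$ it is then tautological on $\T(v)$.
\EndProof

\subsection{Generators and relations}\label{sec-proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Let $0\leq q\leq2\delta(v)-C$, with $C$ so large that Propositions \ref{theta} and \ref{stability} and Lemma \ref{bottom} apply to all $v_j$, $j\geq0$. We work in degrees $\leq q$ for $H^*$, and in degrees $\leq q-1$ for $\hH^*$. The two propositions show that the Betti numbers of $\M(v_j)$ are independent of $j$.

Let $\theta_j\in\hH^{-1}(\T(v_j))$ correspond to $1\in H^0(\M(v_j))$. By Lemma \ref{bottom}, $p'^*\theta_{j+1}=p^*\eta_j$ for some class $\eta_j$. The projection formula gives
\begin{equation}\label{module}
\sigma(\beta\cup\theta_{j+1})=\sigma(\beta)\cup\eta_j,\qquad\beta\in H^*(\T(v_{j+1})).
\end{equation}

{\bf Step 1: Large $j$.}
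For $j\gg0$ we have $H^*(\T(v_j))=H^*(\M(v_j))$, by Lemma \ref{codim}. The left hand side of (\ref{module}) is then injective in $\beta$. So $\sigma:H^*(\T(v_{j+1}))\to H^*(\T(v_j))$ is injective, and hence bijective.

Fix such a $j$, and choose $a$ as in Lemma \ref{extend} for $v_j$. For $N\gg0$, every class on $\T(v_{j+N})$ extends to $\T^a(v_{j+N})$, by Lemma \ref{codim}. Applying $\sigma^N$, we see that every class on $\T(v_j)$ extends to $\T^a(v_j)$. It is therefore tautological.

For a fixed $a'$, the map $J\mapsto\OO_S^{\oplus(r-1)}\oplus J$ sends $\T(w)$ to $\T^{a'}(v_j)$, where $w=v_j-(r-1)[\OO_S]$. By Lemmas \ref{rank-one}(2) and \ref{codim}, $\tau^*$ is injective on $\M(v_j)$ for some large $j$. Hence the common Betti numbers of the stacks $\M(v_j)$ are those of $\B_v$.

{\bf Step 2: Descent to $j=0$.}
Suppose that $\theta_{j+1}$ generates $\hH^*(\T(v_{j+1}))$ over the tautological ring. By Proposition \ref{stability} and (\ref{module}), $\eta_j$ generates $\hH^*(\T(v_j))$ over the tautological ring. The group $\hH^{-1}(\T(v_j))$ is one-dimensional, so $\theta_j$ is a generator as well. By descending induction and Proposition \ref{theta}, the map $\tau^*:H^*(\B_v)\to H^*(\M(v))$ is surjective. The dimensions agree, so it is bijective.

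{\bf Step 3: Integral coefficients.}
This holds for every field, with the same $C$. So the relative integral homology of $\tau$ vanishes in degrees $\leq q$. Increasing $C$ by one gives the first assertion of the theorem. Parts 1 and 2 follow from (\ref{free}).

{\bf Step 4: The moduli space.}
Under the hypotheses of part 3, $\M(v)\to M(v)$ is a $\CC^*$-gerbe. The pairing $\chi(\cdot\cup\cdot)$ on $K^0_{top}(S)$ is perfect, so there is a class $y$ with $\chi(y\cup v)=1$. Push $y\cup[\E]$ forward to $\M(v)$. Its first Chern class restricts to a generator on each fiber $B\CC^*$, so $\M(v)\simeq M(v)\times B\CC^*$. A universal class in the sense of \cite[\S3]{Mar} is the pullback of $[\E]$ by a topological section of the gerbe. Pullback by a section is split surjective on integral cohomology, and part 3 follows.
\EndProof

\section{Sharpness of the range}\label{sec-sharp}

We prove Theorem \ref{sharp} in this section.

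For part 1, twist so that $-1\leq\mu(v)<0$. Then $H^0(E)=H^2(E)=0$ on $\M(v)$. So $-R\Gamma(\E)$ is the class of a vector bundle of rank $n=-\chi(v)=\delta(v)+O(1)$. Its Chern class $c_{n+1}$ vanishes on $\M(v)$, but not on $\B_v$, by (\ref{free}).

For part 2, we cross a wall along which $\Ext^2$ jumps over an elliptic curve.

{\bf Step 1: The surface.}
Blow up $\PP^2$ at $10$ points of a smooth cubic and at the $64$ base points of a general pencil of octics. Let $\Gamma$ be the proper transform of the cubic, $h$ the class of a line, and $R$ the sum of the last $64$ exceptional curves. Then $\Gamma^2=-1$ and $K_S=R-\Gamma$. Put
\[
c_1=\xi:=K_S-\Gamma=R-2\Gamma .
\]
This class is primitive, and $\chi(\OO_S(\xi))=0$. The classes $h$ and $f=8h-R$ are nef, with $\xi\cdot h=-6$ and $\xi\cdot f=16$. So $\xi^\perp$ meets the ample cone. Moreover,
\[
(K_S+j\xi)\cdot h=-6j-3,\qquad(K_S+j\xi)\cdot f=16j+40 .
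\]
Hence, for odd $j$, the class $K_S+j\xi$ is effective only when $j=-1$.

Given a compact subset of the ample cone, only finitely many classes $\zeta$ are orthogonal to one of its points and have $K_S+\zeta$ effective. So we can choose the rays of $H_\pm$ close to a general ample point of $\xi^\perp$, on opposite sides, such that every such $\zeta$ orthogonal to a point of $[H_-,H_+]$ is a multiple of $\xi$. We may also arrange that $\xi\cdot H_\pm$ is odd.

{\bf Step 2: The flips.}
Let $n=c_2\geq1$ and $M_\pm=M_{H_\pm}(2,\xi,n)$. By \cite{EG,MW}, these spaces are joined by a finite chain of projective moduli spaces, in which consecutive members share an open subset. Its two complements are disjoint unions of families of projective spaces $\PP\Ext^1(E_2,E_1)$ and $\PP\Ext^1(E_1,E_2)$ respectively. Here $E_i=I_{Z_i}\otimes L_i$ varies over a product of two Hilbert schemes. The class $c_1(L_1)-c_1(L_2)$ is congruent to $\xi$ modulo $2$, and is orthogonal to a point of $[H_-,H_+]$.

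The groups $\Hom$ between $E_1$ and $E_2$ vanish. By Step 1 so do the groups $\Ext^2$, with one exception. For $E_1=I_{Z_1}(\xi)$ and $E_2=I_{Z_2}$, with lengths $n_1+n_2=n$, the group $\Ext^2(E_2,E_1)$ is one-dimensional on
\[
J_{n_1,n_2}:=\{(Z_1,Z_2):I_{Z_1}(-\Gamma)\subset I_{Z_2}\}.
\]
So $\ext^1(E_2,E_1)$ equals $n+1$ on $J_{n_1,n_2}$, and $n$ elsewhere.

Let $h^i(X)$ be the Hodge number $h^{n+1,n}$ of the mixed Hodge structure $H^i_c(X,\mathbb Q)$. It vanishes for projective bundles over products of Hilbert schemes of $S$. For the exceptional family it equals $h^{1,0}(H^{i-2n}(J_{n_1,n_2}))$.

{\bf Step 3: The Hodge numbers.}
Let $\bar J\subset\Sym^{n_1}S\times\Sym^{n_2}S$ be the image of $J=J_{n_1,n_2}$. The map $J\to\bar J$ preserves the Hodge numbers $h^{p,0}$ in each degree. To see this, order the points of $Z_2$, and consider the space of compatible complete flags of subschemes of $Z_2$. It maps to the ordered version of $J$, and also to the space where only $Z_1$ and the ordered points are retained. Both maps are towers of projectivized coherent sheaves with non-empty fibers, and such maps preserve $h^{p,0}$. Take invariants of the symmetric group, and then repeat the argument for $Z_1$.

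The strata of $\bar J$ are
\[
\Sym^j(S\setminus\Gamma)\times\Sym^{n_1-j}S\times\Sym^{n_2-j}\Gamma,\qquad0\leq j\leq\min(n_1,n_2).
\]
The only part of $H^*_c(S\setminus\Gamma)$ of type $(p,0)$ is $H^{1,0}(\Gamma)$, in degree $2$. So the strata contribute one class of type $(1,0)$ in degree $1$ if $n_2\geq1$, one in degree $2$ if $n_1,n_2\geq1$, and no others. Summed over $n_1+n_2=n$, the alternating count is $-n+(n-1)=-1$.

The long exact sequences of the flips now show that $h^i(M_+)=h^i(M_-)$ unless $2n+1\leq i\leq2n+3$, while the alternating sums of the $h^i(M_\pm)$ differ. Hence $h^i(M_+)$ or $h^i(M_-)$ is non-zero for some $i\leq2n+3$. On a rational surface the K\"unneth factors of a universal sheaf are algebraic classes, so tautological classes have Hodge type $(p,p)$. They cannot span this cohomology group.
\EndProof

\end{document}
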